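\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fol}{\mbox{\rm F\o l}}
\newcommand{\1}{\mathbf 1}

\begin{document}
\title{Isoperimetric profiles and random walks on finitely generated simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve, up to subpolynomial factors, the inverse problem for the speed and the entropy of random walks on finitely generated simple groups: every regular function between $\sqrt n$ and $n$ occurs, for all generating sets at once. We also prescribe F\o lner functions of simple groups and obtain every return probability exponent in $[3/7,1)$. The groups come from topological full groups of minimal subshifts. For Sturmian subshifts the walk is diffusive up to a logarithmic factor, and for the Fibonacci subshift the return probability is $\exp(-n^{1/2+o(1)})$.
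\end{abstract}

\section{Introduction}

\subsection{Some history}
Since Kesten's thesis \cite{Kes}, a guiding question has been how much of the algebraic structure of a group is visible to a random walk. Amenability is visible, and so is virtual nilpotence. In the opposite direction, one tries to build groups on which the walk has a prescribed behavior. After work of Erschler \cite{Ers}, Pittet and Saloff-Coste \cite{PSC}, Amir and Vir\'ag \cite{AV} and others, Brieussel and Zheng \cite{BZ} solved this inverse problem for groups of exponential growth. All these examples are built from wreath products. They have many normal subgroups, and the computations rely on them.

Simple groups entered the subject with the theorems of Matui \cite{Mat} and of Juschenko and Monod \cite{JM}: the derived subgroup of the topological full group of an infinite minimal subshift is finitely generated, simple and amenable. Cornulier \cite[Question 1]{Cor} asked for estimates of the return probabilities and F\o lner functions in this setting, and whether they depend on the subshift. The closest earlier result is due to Matte Bon \cite{MB}. He bounded the entropy from above for subshifts of subquadratic complexity, and deduced upper bounds on the F\o lner function and lower bounds on the return probability. We know of no earlier infinite simple group for which the exponent of the speed, or of the return probability, was determined and found to be less than $1$.

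Topological full groups are defined by piecewise actions, like the pocket extensions and bubble groups studied by Saloff-Coste and Zheng \cite{SZ}. In a pocket extension, the extra generator makes one transposition. In a full group, a generator makes transpositions all along each orbit. We show that these can be used in parallel with almost no loss, and we obtain matching upper and lower bounds.

\section{Profiles, speed and entropy of simple groups}

Let $\mu$ be a symmetric, finitely supported probability measure whose support generates a group $G$. All measures called $\mu$ below are of this kind. Let $X_n=s_n\cdots s_1$ be the left random walk. Its speed is $L(n)=\mathbf E|X_n|$, its entropy $H(n)$ is the Shannon entropy of $X_n$, and its return probability is $\Phi(n)=\mu^{(2n)}(\id)$. The profiles $\Lambda_1,\Lambda_2$ and the F\o lner function are recalled in Section \ref{sec-iso}. We write $G_\Omega$ for the simple amenable group attached to an infinite minimal subshift $\Omega$.

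On an infinite group, $c\sqrt n\le L(n)\le Cn$ by \cite{LP}. Simple groups fill this range.

\begin{theorem}\label{th-speed}
Let $f:[1,\infty)\to[1,\infty)$ satisfy $f(1)=1$, with $f(t)/\sqrt t$ non-decreasing and $f(t)/t$ non-increasing. There is a minimal subshift $\Omega$ such that, for every $\mu$ on $G_\Omega$ and all large $n$,
$$\frac{c\,f(n)}{(\log n)^2}\le H(n)\le CL(n)\le f(n)(\log n)^{C\sqrt{\log n}}.$$
In particular, every $\beta\in[1/2,1]$ is the speed exponent and the entropy exponent of a finitely generated simple amenable group.
\end{theorem}

\begin{theorem}\label{th-profile}
Let $F:[1,\infty)\to[1,\infty)$ satisfy $F(1)=1$, with $F(t)/t^{3/2}$ non-decreasing and $F(2t)/F(t)$ bounded. There is a minimal subshift $\Omega$ such that, on $G_\Omega$, both $\log\Fol(n)$ and $\log\Lambda_2^{-1}(n^{-2})$ are of the form $F(n)(\log n)^{O(1)}$. In particular, for every $\gamma\in[3/7,1)$ there is a finitely generated simple group with
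$$\Phi(n)=\exp\big(-n^{\gamma}(\log n)^{O(1)}\big).$$
\end{theorem}

So the invariants in Cornulier's question do depend on the subshift. The next theorem treats the most classical examples. For these, the entropy bound of \cite{MB} gives only $L(n)\le n^{3/4+o(1)}$.

\begin{theorem}\label{th-sturm}
Let $\Omega$ be a Sturmian subshift.
\begin{enumerate}
\item For every $\mu$ on $G_\Omega$ and $n\ge2$, we have $c\sqrt n\le L(n)\le C\sqrt n(\log n)^{11/2}$.
\item For infinitely many $n$, we have $\log\Fol(n)\ge n^{3/2}(\log n)^{-C}$.
\item If $\Omega$ is the Fibonacci subshift, then $\Fol(n)=\exp(n^{2+o(1)})$ and $\Phi(n)=\exp(-n^{1/2+o(1)})$.
\end{enumerate}
\end{theorem}

The proofs rest on three estimates that apply to general minimal subshifts: a bound on word length (Theorem \ref{th-length}), a lower bound on entropy (Theorem \ref{th-entropy}), and a construction of test functions (Proposition \ref{pro-test}). Constants $c,C>0$ may depend on $\Omega$, on $\mu$ and on the word metric, and may change from line to line.

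\section{Preliminaries}

\subsection{Topological full groups and lanes}\label{sec-full}
Let $\Omega$ be an infinite minimal subshift over a finite alphabet, with shift $(Tx)_i=x_{i+1}$. Its complexity $p(r)$ is the number of its words of length $\lfloor r\rfloor$. By the Morse--Hedlund theorem, $p(r)>r$. A function on $\Omega$ has \emph{radius} $r$ if it depends only on $x_{[-r,r]}$.

The full group $[[T]]$ consists of the homeomorphisms $gx=T^{k_g(x)}x$ with $k_g:\Omega\to\Z$ continuous, and $G=G_\Omega$ is its derived subgroup. We say that $g$ has \emph{range} $r$ if $k_g$ has radius $r$ and $|k_g|\le r$. Ranges add under products and at most double under inversion.

For $x\in\Omega$, the formula $g_x(i)=i+k_g(T^ix)$ defines an action of $[[T]]$ on $\Z$. We think of it as moving particles. The \emph{index} of a permutation of $\Z$ with bounded displacement is the net number of particles that cross the cut between $i$ and $i+1$. It does not depend on $i$ and is a homomorphism to $\Z$. Hence it vanishes on commutators and on involutions.

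\begin{lemma}\label{lem-trans}
A bijection between finite subsets of $\Omega$ that keeps each point in its $T$-orbit is the restriction of an element of $G$.
\end{lemma}
\begin{proof}
Extend it to a product of $3$-cycles, each within one orbit. Realize each of these by a $3$-cycle of small clopen neighborhoods, which is a commutator in $[[T]]$.
\end{proof}

Fix a non-empty clopen set $Y\subset\Omega$ whose return time $h$ is at least $8$, and let $S$ be the first return map. Write $(y,i)=T^iy$ for $y\in Y$ and $0\le i<h(y)$. The points with second coordinate $i$ form \emph{lane} $i$. There are finitely many lanes, and lanes $0,\dots,7$ are full copies of $Y$. Code $y\in Y$ by the letter $y_{[-C,C]}$ with $C$ large. This makes $(Y,S)$ an infinite minimal subshift, with complexity
$$C^{-1}p(r)\le p_Y(r)\le p(Cr).$$
From now on $y_j$ denotes the $j$-th letter of this coding. A function of radius $r$ on $Y$ depends only on $y_{-r},\dots,y_r$.

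\begin{example}[Sturmian subshifts]\label{exa-sturm}
These are the codings of irrational rotations with $p(r)=r+1$; see \cite[Chapter 6]{Fogg}. Let $q'<q$ be consecutive denominators in the continued fraction of the angle $\alpha$. The short arc between $0$ and $q'\alpha$ defines a clopen set $Y_q$ of radius $O(q)$, with return times $q$ and $q+q'$. The return map, coded by the return time, is again Sturmian. For the Fibonacci subshift it is again the Fibonacci subshift.

On a Sturmian subshift over $\{0,1\}$, the functions $1,y_1,\dots,y_m$ are linearly independent over $\mathbb F_2$, because a linear recurrence would force bounded complexity. They therefore span all $\mathbb F_2$-valued functions of $y_1,\dots,y_m$.
\end{example}

\subsection{Isoperimetric profiles}\label{sec-iso}
For a symmetric probability measure $\eta$ on $G$ and $j=1,2$, set
$$\Lambda_{j,\eta}(v)=\inf\Big\{\tfrac12\sum_{g,s}|\psi(sg)-\psi(g)|^j\eta(s):\ \|\psi\|_j=1,\ |\mathrm{supp}\,\psi|\le v\Big\}.$$
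Write $\Lambda_j=\Lambda_{j,\mu}$, $\Lambda_j^{-1}(t)=\inf\{v:\Lambda_j(v)\le t\}$ and $\Fol(n)=\Lambda_1^{-1}(1/n)$. We use three standard facts:
\begin{gather}
\tfrac12\Lambda_{1,\eta}^2\le\Lambda_{2,\eta}\le\Lambda_{1,\eta},\label{cheeger}\\
\Lambda_{1,\eta}\le C\ell\,\Lambda_1\quad\mbox{if $\eta$ is supported in the ball of radius $\ell$},\label{compare}\\
(1-\Lambda_{2,\eta}(v))^{2n}\le v\,\eta^{(2n)}(\id).\label{jensen}
\end{gather}
The last one is Jensen's inequality for a spectral measure. In the other direction, $\Phi(n)\le C/V(cn)$, where $V$ is defined by $t=\int_1^{V(t)}\frac{dv}{v\Lambda_2(v)}$; see \cite{Cou}. Thus an upper or lower bound of the form $(\log v)^{-2/\theta}$ on $\Lambda_2(v)$ gives a bound $n^{\theta/(\theta+2)}$ on $-\log\Phi(n)$, in the same direction. Factors $(\log\log v)^{O(1)}$ become factors $(\log n)^{O(1)}$.

\section{Word length}

\subsection{Commutator computations}
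Let $\phi:Y\to\mathbb F_2$ be continuous, and let $\gamma$ be a permutation of lanes that exist over the support of $\phi$. Define $\gamma^\phi\in[[T]]$ to apply $\gamma$ over the points where $\phi=1$ and to fix everything else. It belongs to $G$ if $\gamma$ is even. We identify clopen sets with their indicator functions. Set
$$\|\phi\|=\max\{|\gamma^\phi|:\ \gamma\mbox{ a double transposition of }\{0,\dots,7\}\}.$$
A \emph{belt} acts as $S$ on some of the lanes $0,\dots,7$, as $S^{-1}$ on equally many others, and trivially elsewhere. It is the commutator of its first half with an exchange of lanes. So the finitely many belts lie in $G$.

Part (3) of the next lemma is Barrington's device \cite{Bar}.

\begin{lemma}\label{lem-calc}
\begin{enumerate}
\item $\|\sum_i\phi_i\circ S^{d_i}\|\le\sum_i\|\phi_i\|+C\max_i|d_i|$.
\item $|\gamma^\phi|\le C\|\phi\|$ for every even $\gamma$ for which $\gamma^\phi$ is defined.
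\item $\|\phi_1\cdots\phi_s\|\le s^C\max_i\|\phi_i\|$.
\item Any $N\ge2$ words of $Y$ of length $\ell$ are separated by $s=\lceil2\log_2N\rceil$ functions $\lambda_1,\dots,\lambda_s$ of $y_{[0,\ell)}$ with $\|\lambda_i\|\le C\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For a double transposition $\gamma$ we have $\gamma^{\phi+\psi}=\gamma^\phi\gamma^\psi$. If $B$ is the belt acting as $S$ on the four lanes moved by $\gamma$, then $\gamma^{\phi\circ S^d}=B^{-d}\gamma^\phi B^d$. Multiply these elements in increasing order of $d_i$.

(2) Let $j\ge7$ be minimal such that $\gamma$ moves only lanes in $\{0,\dots,j\}$. Write $\gamma$ as a bounded product of conjugates of $(01)(23)$ by even permutations $\delta$ of these lanes. Then conjugate $((01)(23))^\phi$ by the finitely many elements $\delta^{\{h>j\}}$.

(3) A double transposition is a commutator $[\alpha,\beta]$ of two $3$-cycles, and $[\alpha^\phi,\beta^\psi]=[\alpha,\beta]^{\phi\psi}$. So $\|\phi\psi\|\le C\max(\|\phi\|,\|\psi\|)$. Multiply along a balanced binary tree.

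(4) Take $\lambda_i(y)=\sum_{0\le j<\ell}\phi_{ij}(y_j)$ with independent uniformly random functions $\phi_{ij}$ on the alphabet. Two given words fail to be separated with probability $2^{-s}$, so some choice separates all pairs. The bound on $\|\lambda_i\|$ follows from (1).
\end{proof}

\subsection{Statement of the main estimate}
An element of range $r$ is described by $p(2r+1)$ integers. In the spirit of Lupanov's theorem on circuits \cite{Lup}, its word length is not much larger than this description.

\begin{theorem}\label{th-length}
Let $r\ge2$ and $g=g_m\cdots g_1$. Assume that each $g_i$ is a commutator of two elements of $[[T]]$ of range $r$, and that each $g_i\cdots g_1$ has range $r$. Then, with $\rho=Cr\log r$ and $C$ independent of $m$,
$$|g|\le p(\rho)\,(\log p(\rho))^{C\sqrt{\log r}}.$$
If $\Omega$ is Sturmian, then $|g|\le Cr(\log r)^5$.
\end{theorem}

\subsection{The cost of an arbitrary function}
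Let $\Xi(\rho)$ be the largest value of $\|\phi\|$ over functions $\phi$ of radius $\rho$.

\begin{proposition}\label{pro-xi}
For integers $\rho\ge2$, we have $\Xi(\rho)\le p(C\rho)(\log p(C\rho))^{C\sqrt{\log\rho}}$. If $\Omega$ is Sturmian and $Y=Y_q$ for a fixed $q\ge8$, then $\Xi(\rho)\le C\rho$.
\end{proposition}

The Sturmian case follows from Example \ref{exa-sturm} and Lemma \ref{lem-calc}(1). The general case needs a lemma on words.

\begin{lemma}\label{lem-words}
Let $\ell\ge3m$, let $W$ be a word of length $\ell+m-1$, and set $w_t=W[t,t+\ell)$ for $0\le t<m$. The indices $t$ can be split into two classes, each with an offset $o\in[0,\ell-3m]$, such that within a class the factor $w_t[o,o+3m)$ determines $w_t$.
\end{lemma}
\begin{proof}
We are done if, for some $o$, these $m$ factors are distinct. Otherwise, for each $o$ there are $t<t'$ such that $W[t+o,t'+o+3m)$ has period $t'-t$. So every $W[o+m,o+3m)$ has a period less than $m$. Let $q$ be the least period of $W[m,3m)$, and let $[\alpha,\beta)$ be the maximal $q$-periodic interval containing $[m,3m)$.

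By the Fine--Wilf theorem \cite{FW}, a word of length at least $q+d$ with periods $q$ and $d$ has period $\gcd(q,d)$. Consequently, if an interval of period $d<m$ meets $[\alpha,\beta)$ in at least $2m-1$ positions, then $q$ divides $d$ and the interval lies in $[\alpha,\beta)$. Induction on $o$ now gives $[m,\ell)\subset[\alpha,\beta)$.

For the class $t<\alpha$ take $o=0$. A coincidence between $t<t'$ would put $[t,t'+3m)$ inside $[\alpha,\beta)$, which is impossible. For the class $t\ge\alpha$ take $o=\ell-3m$. A coincidence between $t<t'$ gives $t'+\ell\le\beta$ and $q\mid t'-t$. Hence $w_t=w_{t'}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-xi}]
For a set $E$ of words of length $\ell$, let $\1_E$ indicate that $y_{[0,\ell)}\in E$. Let $I(m)$ be the largest $\|\1_E\|$, where $E$ is a set of factors of length $3m$ of a single word of $Y$ of length $4m-1$. Then $I(1)\le C$. Put $s=\lceil2\log_2p_Y(3\rho)\rceil$. We claim that
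\begin{equation}\label{rec}
I(m')\le2K(s+1)^C\,(I(m)+CKm)\qquad\mbox{if }m\le m'\le\min(Km,\rho).
\end{equation}

Let $E$ be as in the definition of $I(m')$, and put $\ell=3m'$. Cover the $m'$ starting positions by $K$ intervals of length $m$, and apply Lemma \ref{lem-words} to each. This partitions $E$ into at most $2K$ sets $E'$, on each of which a map $z(w)=w[o,o+3m)$ is injective. Let $\lambda_1,\dots,\lambda_s$ separate all words of $Y$ of length $\ell$, as in Lemma \ref{lem-calc}(4). Set
$$e=\1_{z(E')}\circ S^o,\qquad e_i=\1_{z(\{w\in E':\,\lambda_i(w)=1\})}\circ S^o.$$
These functions have norm at most $I(m)+C\ell$. If $e(y)=1$, there is exactly one $w\in E'$ with $z(w)=y_{[o,o+3m)}$, and then $e_i(y)=\lambda_i(w)$. Therefore
$$\1_{E'}=e\prod_{i=1}^s(1+\lambda_i+e_i),$$
and Lemma \ref{lem-calc} gives (\ref{rec}).

Take $K=\lceil e^{\sqrt{\log\rho}}\rceil$ and $j=\lceil\log_K\rho\rceil$. Apply (\ref{rec}) along the sequence $m_i=\lceil\rho/K^{j-i}\rceil\le K^i$, $0\le i\le j$. The ratios $J_i=I(m_i)/K^i$ satisfy $J_i\le2(s+1)^C(J_{i-1}+CK)$. Hence
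$$I(\rho)\le\rho\,(s+1)^{C\sqrt{\log\rho}}.$$

Next, every word $w$ of length $3\rho$ is a factor of at least $\rho$ words of length $4\rho-1$. This is clear if all such words contain $w$. If one of them does not, then some occurrence of $w$ has no other occurrence starting in the preceding $\rho-1$ positions. The $\rho$ windows containing this occurrence differ in the position of their first $w$.

A random choice now shows that $C\rho^{-1}p_Y(4\rho)\log p_Y(4\rho)$ words of length $4\rho-1$ contain, among them, all words of length $3\rho$. After a shift by $\rho$, any function of radius $\rho$ is a sum of that many functions of norm at most $I(\rho)$.
\end{proof}

\subsection{Sorting and proof of Theorem \ref{th-length}}
The following is Pratt's sorting network \cite{Pra}. What matters here is that it is translation invariant.

\begin{lemma}\label{lem-pratt}
Let $\pi$ be a permutation of $\Z$ of index $0$ with $|\pi(i)-i|\le r$. Then $\pi$ is a product of $O(\log^2r)$ involutions, one for each $d=2^a3^b\le2r$, and the involution attached to $d$ only exchanges pairs $(i,i+d)$. Whether it exchanges a given pair is a translation invariant function of the displacements of $\pi$ within distance $Cr\log r$ of $i$. Every initial segment of the product has displacement at most $r$.
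\end{lemma}
\begin{proof}
Call $\pi$ \emph{$d$-sorted} if $\pi(i)<\pi(i+d)$ for all $i$. This holds for $d>2r$. Suppose that $\pi$ is $2d$-sorted and $3d$-sorted. Then the pairs $(i,i+d)$ with $\pi(i)>\pi(i+d)$ are disjoint. If $\tau$ exchanges them, then
$$\pi\tau(i)=\mathrm{median}\,(\pi(i-d),\pi(i),\pi(i+d)).$$
The median is monotone in each argument. So $\pi\tau$ has displacement at most $r$, and it is $e$-sorted whenever $\pi$ is. It is also $d$-sorted, because $\pi(i-d)<\pi(i+2d)$. Treat the numbers $d=2^a3^b\le2r$ in decreasing order. Their sum is $O(r\log r)$. The final permutation is increasing and has index $0$, so it is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-length}]
\emph{Step 1: elementary involutions.} Call an involution \emph{elementary} if it exchanges $(y,i)$ with $(S^ny,j)$ for all $y$ in a set $U\subset Y$ of radius $O(\rho)$. Here $i\ne j$, the integer $n=O(r)$ is constant, and either $n=0$ or $i,j\le7$.

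Apply Lemma \ref{lem-pratt} to all the permutations $g_x$. This writes $g$ as a product of $O(\log^2r)$ involutions in $[[T]]$. Split each into boundedly many pieces according to the lanes of the exchanged points. A piece exchanges $(y,i)$ with $(S^{n(y)}y,j)$ for $y$ in a set $U$. Let $V=\{S^{n(y)}y:y\in U\}$, and choose distinct $a,b\le7$ outside $\{i,j\}$. Conjugation by $(ia)^U(jb)^V$, a product of two elementary involutions, moves the piece to the lanes $a$ and $b$.

Order these two lanes by $(y,a)\to(y,b)\to(Sy,a)$, and apply Lemma \ref{lem-pratt} again. Each resulting involution splits into two pieces with constant $n$. If such a piece stays in one lane, conjugate it once more in the same way. We obtain
$$g=\tau_1\cdots\tau_N,\qquad N=O(\log^4r),$$
where $\tau_k$ is elementary, with set $U_k$. Each $\tau_1\cdots\tau_k$ has range $O(\rho)$, since it is a product of boundedly many involutions and initial segments from Lemma \ref{lem-pratt}. Put $V_k=\sum_{l\le k}\1_{U_l}$ modulo $2$.

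\emph{Step 2: parity.} We need a quantitative form of Matui's signature \cite{Mat}. For $\mathbb F_2$-valued functions on $\Omega$, write $\psi\sim\psi'$ if $\psi+\psi'=\phi+\phi\circ T$ with $\phi$ of radius $C_0\rho$, where $C_0$ is a large fixed constant. This is congruence modulo a vector space, and $\psi\sim\psi\circ T^d$ whenever $|d|$ and the radius of $\psi$ are $O(\rho)$. Suppose that objects are attached to the sites of each orbit by a rule of radius $O(\rho)$. It follows that moving them by $O(\rho)$, according to such a rule, does not change the class of the number attached to the origin.

Let $\iota_g(x)$ be the number of $j>0$ with $g_x(j)<g_x(0)$, modulo $2$. A pair is inverted by $g_xg'_x$ exactly when one, but not both, of the following holds: it is inverted by $g'_x$; its image under $g'_x$ is inverted by $g_x$. So $\iota_{gg'}\sim\iota_g+\iota_{g'}$ for elements of range $O(\rho)$. The hypothesis on $g$ gives $\iota_g\sim0$.

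The involution $\tau_k$ permutes its own inversions and fixes only the exchanged pairs. The other inversions cancel in twos, so $\iota_{\tau_k}\sim\1_{U_k}$. Hence $V_N\sim0$. Summing over $(y,0),\dots,(y,h(y)-1)$, we get
$$V_N=\phi+\phi\circ S\quad\mbox{on }Y,\qquad\mbox{with $\phi$ of radius }C_0\rho.$$

\emph{Step 3: length.} With $\sigma_k=(01)^{V_k}$ and $\sigma_0=\id$, we have
$$g=(\sigma_0\tau_1\sigma_1)\cdots(\sigma_{N-1}\tau_N\sigma_N)\,\sigma_N.$$
Let $\tau_k$ have data $i,j,n$, and choose distinct $a,b\le7$ outside $\{0,1,i,j\}$. If $n\neq0$, let $B$ be a belt acting as $S$ on lane $j$ and as $S^{-1}$ on one lane outside $\{i,j,a,b\}$. Then
$$\sigma_{k-1}\tau_k\sigma_k=((01)(ab))^{V_{k-1}}\cdot B^n((ij)(ab))^{U_k}B^{-n}\cdot((01)(ab))^{V_k}.$$
Also $\sigma_N=\gamma^\phi B^{-1}\gamma^\phi B$, where $\gamma=(01)(23)$ and $B$ now acts as $S$ on lanes $0,1$ and as $S^{-1}$ on lanes $4,5$. By Lemma \ref{lem-calc}(2),
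$$|g|\le C(\log r)^4\,(\Xi(C\rho)+r).$$
Proposition \ref{pro-xi} completes the proof, after enlarging the constant in $\rho$.
\end{proof}

\section{Speed and entropy}

\subsection{Upper bound on the speed}
\begin{theorem}\label{th-upper}
If $p$ is bounded by a polynomial, then for large $n$,
$$L(n)\le p\big(C\sqrt n(\log n)^{3/2}\big)(\log n)^{C\sqrt{\log n}}.$$
If $\Omega$ is Sturmian, then $L(n)\le C\sqrt n(\log n)^{11/2}$.
\end{theorem}
\begin{proof}
We control the range as in \cite{MB}. For fixed $x$, the process $k_{X_t}(x)$ is a symmetric Markov chain on $\Z$ with bounded jumps. By the Carne--Varopoulos bound \cite{Car}, it leaves $[-r,r]$ by time $n$ with probability at most $Cn^2e^{-cr^2/n}$. Until it does so, its trajectory depends on $x$ only through $x_{[-r-C,r+C]}$. Take a union bound over these words, with $r$ a large multiple of $\sqrt{n\log n}$. With probability at least $1-1/n$, all of $X_1,\dots,X_n$ have range $r+C$. Each step is a bounded product of commutators of elements of bounded range, so Theorem \ref{th-length} applies on this event. Outside it, use $|X_n|\le Cn$.
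\end{proof}

\subsection{Lower bound on the entropy}
Let $\xi$ be a $T$-invariant probability measure on $\Omega$. It is also $G$-invariant. Set $\kappa(r)=\sum_{|w|=r}\xi([w])^2$, where $[w]$ is the cylinder of $w$ and $\kappa(0)=1$.

\begin{theorem}\label{th-entropy}
For every infinite minimal subshift, every $\xi$ and every $\mu$,
$$H(n)\ge c\,n\Big(\sum_{0\le r\le\lceil\sqrt n\rceil}\sqrt{\kappa(r)}\Big)^{-2}.$$
\end{theorem}

We compare entropy increments with the tensor square of a harmonic cocycle. This idea comes from \cite{BDKY,Oza}. The new point is the estimate for pairs of particles in Step 3.

\begin{proof}
\emph{Step 1: a bounded harmonic cocycle.} For $x\in\Omega$, give $\Z$ the conductances $c_x(i,j)=\mu\{s:s_x(i)=j\}$. By Lemma \ref{lem-trans} and compactness, consecutive integers are joined by paths of uniformly bounded length. Send a unit current from $N$ to $-N$ in the network restricted to $[-2N,2N]$. No edge carries more than a unit current. So the potential differences $e_N(x,i)$ between $i+1$ and $i$, for $|i|\le N/2$, are uniformly bounded.

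Average $e_N(T^{-i}x,i)$ over $|i|\le N/2$, and let $e$ be a weak-$*$ limit point in $L^\infty(\xi)$. Define $u_x$ by $u_x(0)=0$ and $u_x(i+1)-u_x(i)=e(T^ix)$. Unit flux across a cut is a local linear equation, so it passes to the limit. For almost every $x$, the function $u_x$ therefore has unit flux across every cut. In particular it is harmonic and non-constant. The functions $b(g)(x)=u_x(k_g(x))$ are bounded and satisfy
$$b(gg')=b(g)\circ g'+b(g'),\qquad\sum_s\mu(s)b(s)=0.$$
Let $\chi_j(x)\in\{0,\pm1\}$ record the crossing of the cut $(0,1)$ by the particle at $-j$ under $s_x$. Then $b(s)=\sum_j(e\chi_j)\circ T^j$, a finite sum. Since $s_x$ has index $0$, we have $\sum_j\chi_j=0$. Thus
\begin{equation}\label{cob}
b(s)=\beta_s\circ T-\beta_s\quad\mbox{with }\beta_s\mbox{ bounded}.
\end{equation}

\emph{Step 2: information about the first step.} Let $\delta_n=H(n)-H(n-1)$. This is the mutual information of $s_1$ and $X_n$. It is non-increasing \cite{KV}, so $H(n)\ge n\delta_n$. On $L^2(\xi\otimes\xi)$, put
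$$Q=\sum_s\mu(s)\,b(s)\otimes b(s)\ne0,\qquad P\psi(x,y)=\sum_s\mu(s)\psi(sx,sy).$$
For $\phi\in L^2(\xi)$, let $Z=\langle b(X_n),\phi\rangle$. Since $b(X_t)$ is a martingale,
$$\mathbf EZ=0,\qquad\mathbf E(Z\mid s_1)=\langle b(s_1),\phi\rangle,\qquad\mathbf EZ^2=\sum_{t<n}\langle P^tQ,\phi\otimes\phi\rangle.$$
For laws $\nu,\nu'$, the sum $\sum(\sqrt\nu-\sqrt{\nu'})^2$ is at most the relative entropy $D(\nu\|\nu')$. By Cauchy--Schwarz,
$$|\mathbf E_\nu Z-\mathbf E_{\nu'}Z|^2\le2D(\nu\|\nu')(\mathbf E_\nu Z^2+\mathbf E_{\nu'}Z^2).$$
Take for $\nu'$ the law of $X_n$ and for $\nu$ its law given $s_1=s$, so that $\nu\le C\nu'$. Averaging over $s$ gives $\sum_s\mu(s)\langle b(s),\phi\rangle^2\le C\delta_n\mathbf EZ^2$. Now take $\phi=b(s')$ and average over $s'$. By the spectral theorem,
\begin{equation}\label{info}
\|Q\|_2^2\le C\delta_n\sum_{t<n}\langle P^tQ,Q\rangle\le3C\delta_n\big\langle(1-P+\tfrac1n)^{-1}Q,Q\big\rangle.
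\end{equation}

\emph{Step 3: pairs of particles.} Let $j(x,y)=\min\{|i|:x_i\ne y_i\}$ and $J=\max(j(x,y),j(Tx,y))$. Then $(\xi\otimes\xi)(J\ge r)\le2\kappa(r)$. Constant blocks in $\Omega$ have bounded length. So there is $m$ such that $\min(j(x,y),j(Tx,y))<m$ for all $x,y$.

By Lemma \ref{lem-trans} and compactness, there is a finite set $\Sigma\subset G$ with two properties. Every pair $(x,y)$ is sent to $(Tx,Ty)$ by an element of $\Sigma$. Every pair with $J\le m$ is sent to $(Tx,y)$ by an element of $\Sigma$.

If $m<J<\infty$, shift both coordinates until the larger of the two values of $j$ has decreased to $m$. This takes at most $J$ steps, and the other value is then less than $m$. We can now move the first coordinate alone, and shift back. For $\psi\in L^2(\xi\otimes\xi)$, put $D=\sum_{g\in\Sigma}|\psi\circ g-\psi|$. The path just described gives
$$|\psi(Tx,y)-\psi(x,y)|\le2\sum_{|i|\le J}\big(D(T^ix,T^iy)+D(T^{i+1}x,T^iy)\big).$$
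Moreover $\|D\|_2^2\le C\langle(1-P)\psi,\psi\rangle$.

Let $\ell=\lceil\sqrt n\rceil$ and $A=\sum_{r\le\ell}\sqrt{\kappa(r)}\ge\ell\sqrt{\kappa(\ell)}$. Use (\ref{cob}), then the path bound on $\{J\le\ell\}$, and Cauchy--Schwarz in every term:
\begin{align*}
|\langle Q,\psi\rangle|&\le C\int|\psi(Tx,y)-\psi(x,y)|\,d\xi\,d\xi\le CA\|D\|_2+C\sqrt{\kappa(\ell)}\,\|\psi\|_2\\
&\le CA\,\big\langle(1-P+\tfrac1n)\psi,\psi\big\rangle^{1/2}.
\end{align*}
With $\psi=(1-P+1/n)^{-1}Q$, this bounds the last inner product in (\ref{info}) by $CA^2$. Hence $\delta_n\ge cA^{-2}$.
\end{proof}

\subsection{Proof of Theorem \ref{th-speed}}
We use Toeplitz words of the kind studied in \cite{CK}. Let $a_k\in\{1,2\}$ for $k\ge0$, and put $\rho_k=\prod_{i<k}(3/a_i)$. Define binary sequences $x^{(k)}$, indexed by $n\ge0$, as follows. Positions with residue in $[0,3-a_k)$ modulo $3$ carry the letter $k\bmod2$. The other positions, called \emph{holes}, are filled in order with the letters of $x^{(k+1)}$. A hole at position $n$ receives a letter of index less than $n$, so the recursion terminates. Each letter of $x^{(0)}$ recurs with period a power of $3$. Hence the factors of $x^{(0)}$ define a minimal subshift $\Omega$.

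Passing $k$ times to the holes turns a window of length $r$ in $x^{(0)}$ into a window of $x^{(k)}$ whose length is within $3$ of $r/\rho_k$. The original word is determined by this window and by the $k$ successive starting positions modulo $3$. Thus $p(\rho_k)\le16\cdot3^k$.

Conversely, a word of length $9$ in $x^{(i)}$ determines its position modulo $3$. Indeed, three consecutive holes in one residue class receive letters whose indices cover all residues, so one of them carries the letter $i+1\bmod2$. A word of $x^{(0)}$ of length at least $12\rho_k$ therefore determines the $k$ successive residues. Since each $a_i$ is prime to $3$, these determine its position modulo $3^k$. So $\Omega$ is infinite, each such word has measure at most $3^{-k}$, and $\kappa(\lceil12\rho_k\rceil)\le3^{-k}$.

The choice $a_k=1$ multiplies the ratio $3^k/f(\rho_k^2)$ by a number in $[1/3,1]$. The choice $a_k=2$ multiplies it by a number in $[4/3,2]$. Take $a_k=2$ exactly when the ratio is less than $1$. It then stays in $[1/3,2]$, and
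$$p(r)\le Cf(r^2),\qquad\kappa(r)\le C/f(r^2).$$
Theorem \ref{th-upper} gives the upper bound. Since $f(r^2)\ge f(\ell^2)r^2/\ell^2$ for $r\le\ell$, Theorem \ref{th-entropy} gives the lower bound. Finally, $H(n)\le C(L(n)+1)$ holds in every finitely generated group.\qed

\section{Prescribed isoperimetric profiles}

\subsection{$L^1$-isoperimetric profile lower bound}
As in \cite{Ers}, the lower bound comes from a large cube.

\begin{lemma}\label{lem-cube}
If $p_Y(r)\ge N\ge3$, then $\Lambda_1(2^{N/2})\ge c\,r^{-1}(\log N)^{-C}$.
\end{lemma}
\begin{proof}
Choose $N$ words $w$ of length $r$, and separate them by Lemma \ref{lem-calc}(4). The functions $\phi_w=\prod_i(1+\lambda_i+\lambda_i(w))$ have disjoint non-empty supports and norm at most $Cr(\log N)^C$. The elements $((01)(23))^{\phi_w}$ form a basis of a subgroup $(\Z/2\Z)^N$. Let $\eta$ be uniform on this basis. A set of $v$ vertices of a cube spans at most $\frac12v\log_2v$ edges. Applying this in each coset gives $\Lambda_{1,\eta}(2^{N/2})\ge1/2$. Conclude with (\ref{compare}).
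\end{proof}

\subsection{Test functions}
In \cite{SZ}, long segments that move as a block serve as buffers in the bubble groups. Long powers of a word $u$ play this role here. They carry $|u|$ classes of particles, and each class has to be confined.

Let $r_0$ be a common range for the support of $\mu$. Fix a finite set of words $u$, and for each a multiple $r_u\ge r_0$ of $|u|$. A \emph{run} of $u$ is a power of $u$ of length at least $100r_u$.

\begin{proposition}\label{pro-test}
Suppose that every $x\in\Omega$ is a concatenation of runs alternating with possibly empty words $z$, called islands. Suppose that only finitely many triples $(u,z,u')$ occur, where $u$ and $u'$ are the types of the runs next to $z$. Set $N=\sum(r_u+|z|+r_{u'})$, summing over these triples. Then
$$\Lambda_2(N^{CN})\le C\sum_u|u|/r_u^2,$$
where $C$ does not depend on the words or on the $r_u$.
\end{proposition}
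\begin{proof}
Discard any $u$ that is not used. Let $\mathbb W_u$ be the group of permutations of $\Z$ that commute with translation by $|u|$, and let $\mathbb W=\prod_u\mathbb W_u$. The local rule of a generator $s$, applied to the periodic sequence $u^\infty$, defines $s_u\in\mathbb W_u$. Indeed, the relation $(s^{-1})_us_u=\id$ is local and can be checked inside a run. Let $\Gamma\le G\times\mathbb W$ be generated by the elements $(s,(s_u)_u)$, with the lifted measure $\mu$.

Set $\varphi(t)=\cos(\pi t/2)\1_{|t|\le1}$, and define on $\mathbb W$
$$\psi(w)=\prod_u\prod_{0\le i<|u|}\varphi\Big(\frac{w_u(i)-i}{r_u}\Big).$$
Fix the permutations induced by the $w_u$ on the groups $\Z/|u|\Z$. The displacements $w_u(i)-i$ then range independently over residue classes. Left multiplication by a generator adds to each a fixed integer of size at most $r_0$. The sum of $\varphi(k/r_u)^2$ over any residue class of $k$ modulo $|u|$ equals $r_u/|u|$. Since $\varphi$ is Lipschitz, each factor has normalized inner product at least $1-C/r_u^2$ with its translate. These inner products are non-negative. Multiplying them shows that the Rayleigh quotient of $\psi$ is at most $\lambda=C\sum|u|/r_u^2$.

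The restriction of $\psi$ to some connected component $K$ of its support has Rayleigh quotient at most $\lambda$. Pick $w\in K$. Map $\Gamma$ to $\mathbb W$ by $\gamma\mapsto(\gamma_uw_u)_u$, and let $\Gamma_0$ be the component of the identity in the preimage of $K$. Every $\gamma\in\Gamma_0$ is reached by a path along which all displacements on $u^\infty$ are at most $2r_u$.

Follow the particles of $x\in\Omega$ along this path. Call a site \emph{deep} if it lies in a run of $u$, at distance at least $10r_u$ from both ends. If a particle ever visits a deep site, then its whole trajectory agrees with one on $u^\infty$, by induction forward and backward in time. That trajectory has diameter at most $4r_u$.

So the displacement of a particle that starts at a deep site is given by $\gamma_u$. Any other particle starts in or near an island $z$. It never goes further than $15r_u$ into the left run or $15r_{u'}$ into the right run. Its displacement is $O(N)$ and, for the given path, depends only on $(u,z,u')$ and on its initial position relative to $z$. Hence $\gamma$ is determined by $O(N)$ integers of size $O(N)$, and $|\Gamma_0|\le N^{CN}$.

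Thus $\Gamma_0$ is a finite cover of $K$, and the lift $\Psi$ of $\psi|_K$ to $\Gamma_0$ has the same Rayleigh quotient. Define a function on $G$ by taking the $\ell^2$-norm of $\Psi$ on each fiber of $\Gamma\to G$. This increases neither the Rayleigh quotient nor the size of the support.
\end{proof}

\subsection{Proof of Theorem \ref{th-profile}}
\emph{A model word.} Let $\mathcal P_0=\{1,11\}$. For $j\ge1$, let $\mathcal P_j$ consist of
$$\min\big(|\mathcal P_{j-1}|^2,\lceil F(4^j)/4^j\rceil\big)$$
of the distinct words $\pi0^{4^j}\pi'$ with $\pi,\pi'\in\mathcal P_{j-1}$. These words begin and end with $1$ and have length at most $2\cdot4^j$. Since $F$ is doubling and $F(4^j)/4^j\ge2^j$, the second term gives the minimum for all large $j$.

For $M=4^J$, let $\Pi_M=0^M\pi_10^M\pi_2\cdots0^M$ list all words of $\mathcal P_0,\dots,\mathcal P_{J-1}$. Then $|\Pi_M|\le CF(M)$, and for $1\le m\le M$ the following hold.
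\begin{itemize}
\item[(a)] $\Pi_M$ has at least $cF(m)$ factors of length $m$.
\item[(b)] Deleting from $\Pi_M$ the maximal blocks of at least $m$ zeros leaves pieces of length at most $2m$, among which at most $CF(m)/m$ are distinct.
\end{itemize}
For (a), take $4^{j+1}\le m<4^{j+2}$ and pad the words of $\mathcal P_j$ with zeros in all possible ways. For (b), the pieces belong to $\mathcal P_0$ or to sets $\mathcal P_j$ with $4^j<m$.

\emph{The subshift.} Minimality forbids arbitrarily long powers of a fixed word. So the word that stands for $0$ has to be replaced again and again. We introduce each replacement long before its predecessor runs out.

Start with $u_1=w_0=0$ and $v_1=1$. Given $u_k,v_k$ of common length $q_k$, and $w_{k-1}$, set
$$U_k=u_k^{|w_{k-1}|},\qquad u_{k+1}=U_kw_{k-1}0\,U_k,\qquad v_{k+1}=U_kw_{k-1}1\,U_k.$$
Choose a power of four $M_k\ge e^{q_{k+1}}$. Put $w_k=\sigma_k(\Pi_{M_k})$, where $\sigma_k$ is the substitution
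$$\sigma_k(0)=u_k^{q_k},\qquad\sigma_k(1)=u_k^{q_k-1}v_k.$$
Let $\Omega$ consist of the sequences whose factors all occur in the words $u_k$.

Call $u_{k+1}$, $v_{k+1}$ and $w_k$ the \emph{$k$-blocks}. By induction on $j>k$, the words $u_j,v_j,w_{j-1}$ are concatenations of $k$-blocks, with at most one extra letter between consecutive blocks. The same is then true of every $x\in\Omega$. Each $k$-block contains $u_k$, so $\Omega$ is minimal.

Let $R$ be a large integer, and choose $k$ with $M_{k-1}\le R\le M_k$. Then $100\le q_k\le\log R$.

\emph{Lower bound.} The substitution $\sigma_k$ is injective and has constant length $q_k^2$. By (a), $p(q_k^2R)\ge cF(R)$. In particular $\Omega$ is infinite, and Lemma \ref{lem-cube} gives
\begin{equation}\label{low}
\Lambda_1(e^{cF(R)})\ge R^{-1}(\log R)^{-C}.
\end{equation}

\emph{Upper bound.} We apply Proposition \ref{pro-test} with $\sum|u|/r_u^2\le2R^{-2}$ and
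\begin{equation}\label{Nbound}
N\le CF(R)(\log R)^2.
\end{equation}
Use the word $u_k$ with $r_{u_k}=q_kR$. By (b) with $m=R$, the word $w_k$ splits into runs of $u_k$ and islands, beginning and ending with a run. These islands contribute at most $Cq_k^2F(R)$ to $N$.

Suppose first that $|w_{k-1}|\ge100R$. Then $U_k$ is a run. In the decomposition into $k$-blocks, the remaining islands are $w_{k-1}0$, $w_{k-1}1$ and words of length at most one. Since $|w_{k-1}|\le Cq_{k-1}^2F(R)$, we obtain (\ref{Nbound}).

Suppose now that $|w_{k-1}|<100R$. Then $q=q_{k+1}\le CR\log R$. We also use the word $u_{k+1}$, with parameter $r=q\lceil R/\sqrt q\rceil$. It satisfies
$$R\sqrt q\le r\le2R\sqrt q\le R^{3/2}\log R\le F(R)\log R.$$
This is where the exponent $3/2$ is needed. The word $U_{k+1}$ is a run, because $|w_k|\ge100R$. Decompose into $(k+1)$-blocks, and then into the words $U_{k+1}$, $w_k$, $w_{k+1}$. Their junctions give boundedly many triples with $|z|\le1$, which contribute $O(r+q_kR)$ to $N$. It remains to split $w_{k+1}$, and there are two cases.
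\begin{itemize}
\item If $q^2\ge200r$, then $u_{k+1}^{q-1}$ is a run. The only non-empty island is $v_{k+1}$, and it contributes $O(r)$.
\item If $q^2<200r$, apply (b) with $m=\lceil100r/q^2\rceil\le600Rq^{-3/2}\le R$. The islands contribute at most $Cq^2F(m)\le Cq^{2-9/4}F(R)$.
\end{itemize}
This proves (\ref{Nbound}), and therefore
\begin{equation}\label{up}
\Lambda_2\big(e^{CF(R)(\log R)^3}\big)\le CR^{-2}.
\end{equation}
Since $F$ is doubling, (\ref{low}), (\ref{up}) and (\ref{cheeger}) give the first assertion. For the second, take $F(t)=t^\theta$ with $\theta=2\gamma/(1-\gamma)\ge3/2$ and use Section \ref{sec-iso}.\qed

\section{The case of Sturmian subshifts}

Here the cube of Lemma \ref{lem-cube} is too small. Instead, Theorem \ref{th-length} lets us run many independent walks in parallel.

\begin{lemma}\label{lem-product}
Let $\nu$ be a symmetric probability measure on a group $\Gamma$ with $\nu^{(2t)}(\id)\le e^{-at^\gamma}$ for all $t\ge1$, where $a>0$ and $0<\gamma<1$. Suppose that $G$ contains $\Gamma^m$, and that the support of $\eta=\nu^{\otimes m}$ lies in the ball of radius $\ell$ of $G$. If $t=\lfloor(am)^{1/(1-\gamma)}\rfloor\ge1$, then $\Lambda_1(e^{t/2})\ge c/\ell$.
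\end{lemma}
\begin{proof}
We have $\eta^{(2t)}(\id)\le e^{-amt^\gamma}\le e^{-t}$. By (\ref{jensen}), $\Lambda_{2,\eta}(e^{t/2})\ge1-e^{-1/4}$. Apply (\ref{cheeger}) and (\ref{compare}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-sturm}]
Part (1) follows from Theorem \ref{th-upper} and \cite{LP}.

For (2), divide the first $q$ lanes over $Y_q$ into $m=\lfloor q/8\rfloor$ sets of eight. On each set, take a double transposition $\delta$, the belt $B$ that advances its four lanes, and the element $\delta^{\phi}$, where $\phi$ indicates that the return time is $q$. The shifts of $\phi$ are linearly independent by Example \ref{exa-sturm}. So $B$ and $\delta^\phi$ generate $\Gamma=(\Z/2\Z)\wr\Z$, which satisfies the hypothesis of Lemma \ref{lem-product} with $\gamma=1/3$; see \cite{PSC}.

These generators and their inverses are commutators of elements of range $O(q)$ supported in their own set of lanes. A simultaneous step in all $m$ copies is therefore a single commutator of elements of range $O(q)$. By Theorem \ref{th-length}, its length is at most $Cq(\log q)^5$. Lemma \ref{lem-product} gives $\log\Fol(Cq(\log q)^5)\ge cq^{3/2}$ for all large denominators $q$.

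For (3), each of the first $q$ lanes over $Y_q$ carries a copy of $G$ itself. Fix a finite symmetric generating set of $G$ made of commutators in $[[T]]$. As before, a simultaneous step in the $q$ copies has length at most $Cq(\log q)^5$. Suppose that
\begin{equation}\label{iterate}
\Lambda_1(v)\ge(\log v)^{-1/\theta-o(1)}.
\end{equation}
Then $\Gamma=G$ satisfies the hypothesis of Lemma \ref{lem-product} for every $\gamma<\theta/(\theta+2)$. Consecutive Fibonacci numbers have bounded ratios, so the lemma gives (\ref{iterate}) with $\theta$ replaced by $1+\theta/2$. By Lemma \ref{lem-cube} we can start from $\theta=1$, and the iteration converges to $2$. Thus $\Fol(n)\ge\exp(n^{2-o(1)})$ and $\Phi(n)\le\exp(-n^{1/2-o(1)})$.

For linear complexity, Matte Bon \cite{MB} proved $\Fol(n)\le\exp(n^{2+o(1)})$ and $\Phi(n)\ge\exp(-n^{1/2+o(1)})$. These are the reverse inequalities.
\end{proof}

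Some questions remain. Groups of exponential growth realize every return exponent in $[1/3,1]$ by \cite{BZ}, and we do not know whether an infinite simple group can have one in $[1/3,3/7)$. Theorem \ref{th-sturm}(2) shows that Sturmian subshifts cannot go below the corresponding F\o lner exponent $3/2$. We expect this for all minimal subshifts, but have not proved it. We also do not know whether an infinite finitely generated simple group can have $L(n)\le C\sqrt n$, with no logarithmic factor.

\end{document}
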